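# Superpolynomial Lower Bounds for Certifying Planted Cliques by Convex Relaxation and Cutting Planes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of proving that a graph has no clique on $k$ nodes, which an exact method must solve before it can declare a clique maximum. We start from the theta body relaxation and allow it to be strengthened by branching on variables and by cutting planes with arbitrary real coefficients. For an $N$-node random graph with edge probability $p$, with or without a planted dense subgraph, we show that every such proof has $N^{\Omega(\sqrt k)}$ steps, provided that $k=O(\log N)$ and $p^k\ge N^{-O(1)}$. In particular, certifying the clique number of $G(N,1/2)$ to within any constant factor takes $N^{\Omega(\sqrt{\log N})}$ steps. The same bound holds for general resolution and cutting planes refutations of the standard $k$-clique formulas on random graphs.

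## 1 Introduction

We consider the *clique certification problem*: given a graph $G$ and an integer $k$, prove that $G$ has no $k$-clique. This is the second half of the maximum clique problem, and it is the simplest case of bounding the density of $k$-node subgraphs. Exact solvers attack it with a convex relaxation. When the relaxation is not tight, they add cutting planes and branch.

Ames and Vavasis [3] and Ames [2] showed that one convex program recovers, and certifies, a planted clique or dense subgraph of size $\Omega(\sqrt N)$ in a dense random graph. Ames also asked whether convex relaxation can reach planted subgraphs of polylogarithmic size. Low levels of the Lovász–Schrijver and sum-of-squares hierarchies cannot [12, 5]. These results concern fixed relaxations. They do not cover a solver that chooses its cuts after seeing the graph, derives new cuts from old ones to any depth, and reuses them between branches. We prove that such a solver needs superpolynomially many steps for cliques of logarithmic size, however its choices are made.

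Lower bounds of this kind go back to Chvátal [9]. They have mostly been sought for resolution, the special case in which every cut is a clause. On random graphs, the optimal bound $N^{\Omega(k)}$ is known for tree-like resolution [7] and regular resolution [4]. A bound of the same form holds, for $k=O(\log N)$, for Sherali–Adams proofs with bounded coefficients [11]. For general resolution, the bounds of [6, 19] are superpolynomial only when $k$ is well above $\log N$, and those of [17, 10] concern a binary encoding of the problem. The standard encoding with $k=O(\log N)$ was left open in [4]; see also [8]. We know of no earlier superpolynomial bound for it on random graphs, for either general resolution or cutting planes. We prove one for both, although with exponent $\sqrt k$ rather than the expected $k$.

Our argument belongs to the family of bottleneck counting proofs [16, 20]. From Garg, Göös, Kamath and Sokolov [13] and Lovett et al. [18] we take the idea of discarding a small set of inputs at each line of a proof and then walking backwards through the proof. We also use the density-restoring partitions of [14] and the spread families of [1]. The papers [13, 18] divide the input between two players. We divide it among a large constant number of players, each of whom holds a clique. The main new step is Lemma 4.6. It lets us work at a level of spreadness low enough to be paid for by the discarded inputs of a single player.

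The paper is organized as follows. Section 2 defines certificates and states the main theorem. Section 3 gives the corresponding theorem for propositional formulas. Both are proved in Section 4, with two auxiliary lemmas deferred to the appendices. Section 5 lists what remains open.

## 2 The Maximum Clique Problem

Let $G=(V,E)$ have $N$ nodes, and let $H_k$ be the set of vectors in $\{0,1\}^V$ with exactly $k$ ones. We relax the characteristic vectors of cliques to the theta body [15] of the complement of $G$:
$$
\mathrm{TH}(G)=\{x:\ \exists\, X\succeq xx^T,\ \operatorname{diag}X=x,\ X_{uv}=0\text{ for all distinct nonadjacent }u,v\}.
$$
The $0/1$ points of this set are exactly the cliques. Its points satisfy $\sum_{v\in I}x_v\le1$ for every independent set $I$, so it is contained in the usual linear relaxations.

A *region* is a set
$$
R=\{x\in H_k:\ x_v=1\ (v\in O),\quad x_v=0\ (v\in Z),\quad a^Tx<b\},
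$$
where $O,Z\subseteq V$, $a\in\mathbb R^V$ and $b\in\mathbb R$ are arbitrary. To say that $R$ contains no clique is to say that the cut $a^Tx\ge b$ is valid on the branch that fixes $O$ and $Z$. A *certificate of length $m$* is a sequence of regions $R_1,\dots,R_m$ with $R_m=H_k$ in which each $R_i$ satisfies one of the following.

- $(c_1)$ The convex hull of $R_i$ is disjoint from $\mathrm{TH}(G)$.
- $(c_2)$ $R_i\subseteq R_{i'}\cup R_{i''}$ for some $i',i''<i$.

By induction no $R_i$ contains a clique, so $G$ has no $k$-clique.

Rule $(c_1)$ supplies every inequality valid for the relaxation on a branch. Rule $(c_2)$ supplies every sound inference from two earlier cuts. This includes nonnegative combination, Chvátal–Gomory rounding, split cuts, and the merging of two branches. A run of branch-and-cut that branches on variables and uses these cuts therefore yields a certificate of length polynomial in $N$ and in its number of branches and cuts. We do not restrict the coefficients, and we do not require the steps to be efficiently checkable.

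We consider random graphs constructed as follows.

- $(\rho_1)$ Fix $V^*\subseteq V$ with $|V^*|\le N/2$. Join each pair of nodes outside $V^*$ independently with probability $p$.
- $(\rho_2)$ Choose the edges that meet $V^*$ arbitrarily.

This includes $G(N,p)$, for which $V^*=\emptyset$, and the planted dense subgraph model of [2]. An event holds *with high probability* if its probability tends to $1$ as $N\to\infty$.

**Theorem 2.1.** *For every $K$ there are constants $c,k_0>0$ with the following property. Suppose that $G$ is constructed according to $(\rho_1)$ and $(\rho_2)$, and that*
$$
k_0\le k\le K\ln N,\qquad p^k\ge N^{-K}.\tag{2.1}
$$
*Then, with high probability, every certificate that $G$ has no $k$-clique has length at least $N^{c\sqrt k}$.*

Two cases illustrate the theorem. First let $p$ be fixed. The clique number of $G(N,p)$ is close to $2\log_{1/p}N$, and the theorem shows that certifying any constant multiple of this value takes $N^{\Omega(\sqrt{\log N})}$ steps. Similarly, a planted clique of size $C\log_{1/p}N$ with $C>2$ is a maximum clique with high probability, but no certificate of polynomial length proves this.

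Next let $k$ be a large constant and $p=N^{-3/k}$. With high probability $G(N,p)$ has no $k$-clique, yet every certificate has length at least $N^{c\sqrt k}$ for an absolute constant $c$. Thus no bound of the form $f(k)N^{O(1)}$ is possible.

In both cases enumeration gives a certificate of length $N^{O(k)}$. Note also that our cuts are inequalities in the node variables $x$. The matrix variable $X$ enters only through $(c_1)$.

## 3 The $k$-Clique Formula

The statement that $G$ has a $k$-clique is usually written with Boolean variables $x_{i,v}$, for $i\in[k]$ and $v\in V$, and the clauses
$$
\bigvee_{v\in V}x_{i,v},\qquad \neg x_{i,u}\vee\neg x_{i,v}\quad(u\ne v),\qquad \neg x_{i,u}\vee\neg x_{j,v}\quad(i\neq j,\ uv\notin E).
$$
The last family includes the case $u=v$. In the *block formula*, $V$ is divided in advance into $k$ parts whose sizes differ by at most one, and $x_{i,v}$ is set to zero unless $v$ lies in part $i$.

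A clause is a linear inequality on $0/1$ points. A *semantic cutting planes refutation* is a sequence of linear inequalities with real coefficients that ends in $0\ge1$. Each inequality is either a clause of the formula or is implied, over $0/1$ points, by at most two earlier ones. Resolution refutations and ordinary cutting planes refutations are special cases.

**Theorem 3.1.** *For every $K$ there are constants $c,k_0>0$ with the following property. Let $G\sim G(N,p)$ and suppose that (2.1) holds. Then, with high probability, every semantic cutting planes refutation of the $k$-clique formula, or of the block formula, has at least $N^{c\sqrt k}$ lines. In particular, so does every resolution refutation.*

No regularity or tree structure is assumed. As before, the bound is $N^{\Omega(\sqrt{\log N})}$ for $G(N,1/2)$ and $k=\Theta(\log N)$.

## 4 Lower Bounds Under Random Noise

We derive both theorems from a single statement, Theorem 4.1. To prove it, we show that the last line of a short certificate has an object that we call a witness. We then show that a witness can always be passed to an earlier line, although no line of type $(c_1)$ has one.

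### 4.1 Threshold Sequences and Witnesses

We may assume that $K$ is a positive integer and that $N$ is large. Put $n=\lfloor N/(2k)\rfloor$ and fix disjoint $n$-element *blocks* $V_1,\dots,V_k\subseteq V\setminus V^*$. For the block formula, take $V_i$ inside part $i$. Set
$$
P=100K,\qquad w=\lceil k/P\rceil,\qquad \epsilon=\frac1{10P},\qquad \kappa=p^{-w}n^{\epsilon},\qquad h=k\ln n+1,
$$
$$
W=\lfloor\eta\sqrt k\rfloor,\qquad L=8W,\qquad Q=400PL.
$$
Divide the blocks into $P$ *groups*, each of $w$ or $w-1$ blocks.

Since $n\ge\sqrt N$, we have $p^k\ge n^{-2K}$. We can therefore choose $\eta=\eta(K)$ small, and then $k_0$ large, so that $W\ge1$ and
$$
p^{-w}\le n^{1/25},\qquad p^{-4Q^2}\le n^{\epsilon/100},\qquad 4Q^2\le w-1.\tag{4.1}
$$
Because $k=O(\log n)$ and $Q=O(\sqrt k)$, every factor of the form $(k\ln n)^{O(Q)}$ is $n^{o(1)}$. We use this without further comment.

A *partial clique* is a clique contained in the union of the blocks with at most one node in each block. Let $\Omega_j$ be the set of partial cliques that consist of one node from every block of group $j$. For a partial clique $\sigma$, put
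$$
\Omega_j(\sigma)=\{z\in\Omega_j:\ z\cup\sigma\text{ is a partial clique}\}.
$$
Let $\Omega=\Omega_1\times\dots\times\Omega_P$. For $\mathbf z=(z_1,\dots,z_P)\in\Omega$, let $x(\mathbf z)\in H_k$ be the characteristic vector of $z_1\cup\dots\cup z_P$.

A *threshold set* is a set
$$
S=\Big\{\mathbf z\in\Omega:\ \sum_jf_j(z_j)<b\Big\},
$$
where the $f_j$ are arbitrary real functions. A *threshold sequence* is a sequence of threshold sets $S_1,\dots,S_m$ with $S_m=\Omega$ such that, for each $i$, either $\operatorname{conv}x(S_i)$ is disjoint from $\mathrm{TH}(G)$, or $S_i\subseteq S_{i'}\cup S_{i''}$ for some $i',i''<i$.

**Theorem 4.1.** *With high probability, every threshold sequence has length greater than $\frac14n^{W/(2P)}$.*

This implies Theorem 2.1, because the preimage of a region under $x(\cdot)$ is a threshold set. Indeed, let $f_j(z_j)$ be the contribution of $z_j$ to $a^Tx$, plus a large constant if $z_j$ violates a fixing in group $j$. If $O$ contains a node outside the blocks, the preimage is empty.

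It also implies Theorem 3.1. Given $\mathbf z$, set $x_{i,v}=1$ exactly when $v$ is the node of $\mathbf z$ in $V_i$. The points that violate a given line form a threshold set. For a clause of the formula, this set is either empty or consists of points containing two fixed nonadjacent nodes $u,v$, whereas $x_u+x_v\le1$ on $\mathrm{TH}(G)$. In both cases, $\frac14n^{W/(2P)}\ge N^{c\sqrt k}$ with $c=\eta/(16P)$.

We use only two properties of the random graph. They are proved in Appendix A.1.

**Lemma 4.1.** *With high probability, the following hold.*

*(a) For every block $V_i$ and every set $D$ of at most $2w$ nodes from the other blocks, the number of nodes of $V_i$ adjacent to all of $D$ is $(1\pm n^{-1/4})np^{|D|}$.*

*(b) Let $\alpha$ and $\beta$ be independent random tuples of nodes from the blocks, of lengths $a,b\le Q$. Suppose that each entry takes any given value with probability at most $n^{-\epsilon/4}$, and that any two entries of the same tuple coincide with probability at most $n^{-\epsilon/4}$. Then, for every $H\subseteq[a]\times[b]$,*
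$$
\Pr[\alpha_u\text{ is adjacent to }\beta_v\text{ for all }(u,v)\in H]=p^{|H|}\pm2n^{-\epsilon/36}.
$$

From now on, fix a graph with these properties.

Suppose that we pick one node from each of $f$ blocks of a group, subject to $e$ adjacency requirements in all, at most $2w$ of which involve any one picked node. Picking the nodes in turn and using (a), we find that the number of choices is within a factor $2$ of the *nominal count* $n^fp^e$. In particular, if $|\sigma|\le Q$, $T$ is disjoint from $\sigma$, and $z$ is uniform on $\Omega_j(\sigma)$, then
$$
\Pr[z\supseteq T]\le4(np^{2w})^{-|T|}\le4n^{-0.9|T|}.\tag{4.2}
$$

A probability distribution $\mu$ on $\Omega_j(\sigma)$ is *$t$-spread* if $\mu(z\supseteq T)\le t^{-|T|}$ for every $T$ disjoint from $\sigma$ with $|T|\le L$. A nonempty subset of $\Omega_j(\sigma)$ is $t$-spread if its uniform distribution is.

**Lemma 4.2.** *Let $Z\subseteq\Omega_j(\sigma)$ and $t\ge1$. There are a set $C\subseteq Z$, called the $t$-core, and a family $\mathcal H$ with the following properties. The core is empty or $t$-spread. The members of $\mathcal H$ are disjoint from $\sigma$ and have sizes between $1$ and $L$, and at most $ht^a$ of them have size $a$. Every element of $Z\setminus C$ contains a member of $\mathcal H$.*

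*Proof.* While the remaining set is nonempty and not $t$-spread, choose a violating $T$, add it to $\mathcal H$, and delete all elements that contain it. A step with $|T|=a$ multiplies the size of the set by at most $1-t^{-a}$. Since $|Z|\le n^k$, there are at most $t^ak\ln n+1$ such steps. ∎

A *witness* for a set $S\subseteq\Omega$ consists of a partial clique $\sigma$ with $|\sigma|\le Q$ and $\kappa$-spread distributions $\mu_j$ on $\Omega_j(\sigma)$, for $j\in[P]$, such that the product of their supports lies in $S$. Theorem 4.1 follows from three lemmas, proved in Appendix A.2, Section 4.2 and Section 4.3 respectively.

**Lemma 4.3.** *If $S$ has a witness, then $\operatorname{conv}x(S)$ meets $\mathrm{TH}(G)$.*

**Lemma 4.4.** *Let $S$ be a threshold set and let $U=\prod_jU_j\subseteq\Omega$. There are sets $U_j'\subseteq U_j$ with $|U_j\setminus U_j'|\le2n^{-W/(2P)}|\Omega_j|$ such that the following holds. If $S\cap\prod_jU'_j$ has a witness, then there are a partial clique $\sigma$ with $|\sigma|\le W$ and $\kappa/(3h)$-spread sets $Y_j\subseteq\Omega_j(\sigma)$ satisfying*
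$$
|Y_j|\ge n^{-3W}|\Omega_j(\sigma)|,\qquad \prod_jY_j\subseteq S\cap U.
$$

**Lemma 4.5.** *Let $|\sigma|\le W$. For each $j$, let $Y_j\subseteq\Omega_j(\sigma)$ be $\kappa/(6h)$-spread with $|Y_j|\ge\frac12n^{-3W}|\Omega_j(\sigma)|$. Then $\prod_jY_j$ has a witness.*

*Proof of Theorem 4.1.* Suppose that $m\le\frac14n^{W/(2P)}$. Let $U^0=\Omega$, and let $U^i\subseteq U^{i-1}$ be the product set obtained by applying Lemma 4.4 to $S_i$ and $U^{i-1}$. Each factor of $U^m$ contains at least half of $\Omega_j$. By (4.2) it is $\kappa$-spread, so $S_m\cap U^m$ has a witness with $\sigma=\emptyset$.

Let $i$ be the least index for which $S_i\cap U^i$ has a witness. By Lemma 4.3, $S_i\subseteq S_{i'}\cup S_{i''}$ for some $i',i''<i$. Lemma 4.4 gives $\sigma$ and sets $Y_j$ whose product lies in $S_i\cap U^{i-1}$.

Write $S_{i'}=\{\sum_jf_j<b\}$, and let $\theta_j$ be a median of $f_j$ on $Y_j$.

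- If $\sum_j\theta_j<b$, replace each $Y_j$ by $Y_j\cap\{f_j\le\theta_j\}$. The new product lies in $S_{i'}$.
- Otherwise, replace each $Y_j$ by $Y_j\cap\{f_j\ge\theta_j\}$. The new product misses $S_{i'}$, so it lies in $S_{i''}$.

Each set keeps at least half of its elements, so Lemma 4.5 applies. Since $U^{i-1}\subseteq U^{i'}\cap U^{i''}$, one of $S_{i'}\cap U^{i'}$ and $S_{i''}\cap U^{i''}$ has a witness. This contradicts the choice of $i$. ∎

### 4.2 Choice of the Sets $U_j'$

We now prove Lemma 4.4. Write $S=\{\sum_jf_j<b\}$. We delete elements in two stages. The first ensures that spread distributions come with large sets, and the second that witnesses can be made small.

*First stage.* Fix $j$ and a partial clique $\sigma$ with $|\sigma|\le W$. Put
$$
Z(\theta)=\{z\in U_j\cap\Omega_j(\sigma):\ f_j(z)\le\theta\}.
$$
Call $Z(\theta)$ *rich* if it has a $\kappa/(3h)$-spread subset with at least $n^{-3W}|\Omega_j(\sigma)|$ elements. Among the nested sets $Z(\theta)$, let $Z^-$ be the largest that is not rich; it may be empty. Mark its $\kappa/(3h)$-core for deletion. This core has fewer than $n^{-3W}|\Omega_j|$ elements.

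There are at most $n^{2W}$ choices of $\sigma$, so at most $n^{-W}|\Omega_j|$ elements are marked. Delete them, call the resulting set $U_j^\circ$, and put $U^\circ=\prod_jU_j^\circ$.

Suppose that $S\cap U^\circ$ has a witness $(\sigma,\mu_1,\dots,\mu_P)$ with $|\sigma|\le W$. Let $\theta_j$ be the maximum of $f_j$ on the support of $\mu_j$, so that $\sum_j\theta_j<b$. We claim that $Z(\theta_j)$ is rich. Otherwise $\mu_j$ is supported on $Z^-$ minus its core, and Lemma 4.2 gives
$$
1\le\sum_{a\ge1}h\Big(\frac{\kappa}{3h}\Big)^a\kappa^{-a}\le\frac12 .
$$
The large spread subsets of the sets $Z(\theta_j)$ then satisfy the conclusion of the lemma.

*Second stage.* Call $\sigma$ *live* if it is the partial clique of some witness for $S\cap U^\circ$. Call it *minimal* if it is live and no proper subset is live. We claim that, for each set of $s$ blocks, at most $(P\kappa)^s$ minimal partial cliques meet exactly those blocks.

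Suppose that the family $\mathcal F$ of these partial cliques is larger. Choose an inclusion-maximal $\sigma_0$ contained in at least $(P\kappa)^{-|\sigma_0|}|\mathcal F|$ members. More than one member contains $\sigma_0$, so it is a proper subset of each. Let $\sigma$ be a uniformly random member containing $\sigma_0$. By maximality,
$$
\Pr[\sigma\supseteq T]\le(P\kappa)^{-|T|}\qquad\text{whenever }T\cap\sigma_0=\emptyset.
$$

Fix a witness $(\mu_j^\sigma)_j$ for each such $\sigma$, and let $\theta_j(\sigma)$ be the maximum of $f_j$ on the support of $\mu_j^\sigma$. Let $\theta_j$ be the least number with $\Pr[\theta_j(\sigma)\le\theta_j]\ge1/P$. Each event $\theta_j(\sigma)<\theta_j$ has probability less than $1/P$, so some $\sigma$ avoids all of them. Hence $\sum_j\theta_j<b$.

Let $\mu_j$ be the average of $\mu_j^\sigma$ conditional on $\theta_j(\sigma)\le\theta_j$. It is supported on $U_j^\circ\cap\Omega_j(\sigma_0)$. Given $T$ disjoint from $\sigma_0$ with $|T|\le L$, write $T=T_1\cup T_2$, where $T_1$ is the part lying in the $s$ chosen blocks. A sample from $\mu_j^\sigma$ contains $T_1$ only if $\sigma$ does, and it contains $T_2$ with probability at most $\kappa^{-|T_2|}$. If $T_1\neq\emptyset$, the conditional probability that $\sigma\supseteq T_1$ is at most $P(P\kappa)^{-|T_1|}\le\kappa^{-|T_1|}$. Thus $\mu_j$ is $\kappa$-spread and $\sigma_0$ is live. This contradicts minimality and proves the claim.

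For each minimal $\sigma$ with $s=|\sigma|>W$, choose a group $j$ that contains $a\ge s/P$ of its nodes, and delete $\Omega_j(\sigma)$ from $U_j^\circ$. Let $U'_j$ be what remains. Comparing nominal counts gives
$$
\frac{|\Omega_j(\sigma)|}{|\Omega_j|}\le4n^{-a}p^{(w-1-a)s-aw}\le4p^{(w-1)s}n^{-0.9s/P}.
$$
There are at most $(kP\kappa)^s$ minimal partial cliques of size $s$. The factor $p^{ws}$ cancels the factor $p^{-ws}$ in $\kappa^s$, so the fraction of $\Omega_j$ deleted in this stage is at most
$$
\sum_{s>W}4\big(kPp^{-1}n^{\epsilon-0.9/P}\big)^s\le n^{-W/(2P)}.
$$

Finally, suppose that $S\cap\prod_jU_j'$ has a witness with partial clique $\sigma^+$. Then $\sigma^+$ is live and contains a minimal $\sigma$. If $|\sigma|>W$, then for some $j$ all of $\Omega_j(\sigma)\supseteq\Omega_j(\sigma^+)$ was deleted, which is impossible. Hence $|\sigma|\le W$, and the first stage supplies the sets $Y_j$. ∎

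### 4.3 Construction of a Witness

To prove Lemma 4.5, we fix a few more nodes in each group so that the sets become very well spread. We must then check that the nodes fixed in one group do not destroy the sets of the other groups. The next lemma, proved in Section 4.4, does this.

**Lemma 4.6.** *Let $|\sigma|\le Q$, and let $Y\subseteq\Omega_j(\sigma)$ be $n^{1/2}$-spread with $|Y|\ge n^{-L}|\Omega_j(\sigma)|$. Let $s\le Q$, and let $\nu$ be a distribution on $s$-element sets $B$ that are disjoint from $\sigma$ and lie in the blocks outside group $j$. Suppose that*
$$
\nu(B\supseteq T)\le\big(p^{-w}n^{\epsilon/4}\big)^{-|T|}\qquad\text{for all }T.\tag{4.3}
$$
*Then, for some $B$ in the support of $\nu$, the set*
$$
Y_B=\{z\in Y:\ \text{every node of }z\setminus\sigma\text{ is adjacent to every node of }B\}
$$
*supports a $\kappa$-spread distribution.*

*Proof of Lemma 4.5.* We split each $Y_j$ into pieces. While at least half of $Y_j$ remains, choose an inclusion-maximal set $T$, disjoint from $\sigma$ and possibly empty, that is contained in at least a fraction $n^{-|T|/2}$ of the remaining elements. Remove those elements and call them the piece $Y_j(T)$. No $T$ is chosen twice.

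By maximality, $Y_j(T)$ is an $n^{1/2}$-spread subset of $\Omega_j(\sigma\cup T)$. By (4.2),
$$
\tfrac14n^{-3W-|T|/2}\le\frac{|Y_j(T)|}{|\Omega_j(\sigma)|}\le4n^{-0.9|T|}.
$$
It follows that $|T|\le8W=L$ and $|Y_j(T)|\ge n^{-L}|\Omega_j(\sigma\cup T)|$.

Keep only the pieces whose sets $T$ meet one common collection of blocks, chosen so that these pieces cover at least a fraction $\frac12(k+1)^{-L}$ of $Y_j$. Let $T_j$ be the set attached to a uniformly random element of the kept pieces. For nonempty $T$,
$$
\Pr[T_j\supseteq T]\le2(k+1)^L\Big(\frac{\kappa}{6h}\Big)^{-|T|}\le\big(p^{-w}n^{\epsilon/2}\big)^{-|T|}.\tag{4.4}
$$
Choose $T_1,\dots,T_P$ independently. Their union has at most $PL\le Q$ nodes.

We first bound the probability that this union is a clique. Let $E_j$ be the event that $T_1\cup\dots\cup T_j$ is a clique, and let $e_j$ be the number of pairs of its nodes that lie in different groups. We show by induction that $\Pr[E_j]\ge2^{-j}p^{e_j}$. The event $E_1$ always holds. Conditional on $E_{j-1}$, any given node belongs to $T_1\cup\dots\cup T_{j-1}$ with probability at most $2^Pp^{-Q^2}n^{-\epsilon/2}\le n^{-\epsilon/4}$. Lemma 4.1(b) and (4.1) therefore give $\Pr[E_j\mid E_{j-1}]\ge\frac12p^{e_j-e_{j-1}}$. In particular,
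$$
\Pr[E_P]\ge2^{-P}n^{-\epsilon/100}.
$$

Next fix $j$ and $T_j$, and put $B=\bigcup_{i\ne j}T_i$. Call $B$ *bad* if $Y_j(T_j)_B$ supports no $\kappa$-spread distribution on $\Omega_j(\sigma\cup T_j)$. If $B$ were bad with probability greater than $n^{-\epsilon/4}$, then by (4.4) its law conditional on being bad would satisfy (4.3). This contradicts Lemma 4.6, applied to $\sigma\cup T_j$.

Since $Pn^{-\epsilon/4}<2^{-P}n^{-\epsilon/100}$, some choice of $T_1,\dots,T_P$ satisfies $E_P$ and is bad for no group. Then $\sigma^+=\sigma\cup T_1\cup\dots\cup T_P$ is a partial clique with at most $W+PL\le Q$ nodes. The $\kappa$-spread distributions just obtained are supported on $Y_j\cap\Omega_j(\sigma^+)$, so they form a witness. ∎

### 4.4 A Bound on the Number of Joined Pairs

It remains to prove Lemma 4.6. We count the pairs $(z,B)$ with $z\in Y_B$ in two ways.

Let $F$ index the blocks of group $j$ that $\sigma$ does not meet, and write $z(i)$ for the node of $z$ in $V_i$. By (4.1), $|F|\ge Q$. Put
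$$
g(v,B)=p^{-s}\,\mathbf 1[v\text{ is adjacent to all of }B]-1,\qquad g_A(z,B)=\prod_{i\in A}g(z(i),B),
$$
and note that $|g|\le p^{-s}$. For a measure $\nu'$ with $0\le\nu'\le\nu$, define the normalized count
$$
\phi_{\nu'}(z)=\sum_B\nu'(B)\prod_{i\in F}\big(1+g(z(i),B)\big).
$$
Expand the product over subsets of $F$, and group the subsets of size at least $Q$ by their $Q$ smallest elements. This gives $\phi_{\nu'}=\lambda_{\nu'}+\xi_{\nu'}$, where
$$
\lambda_{\nu'}(z)=\sum_{|A|<Q}\ \sum_B\nu'(B)\,g_A(z,B),\qquad \xi_{\nu'}=\sum_{|A|=Q}\psi_A,
$$
$$
\psi_A(z)=\sum_B\nu'(B)\,g_A(z,B)\prod_{i\in F,\ i>\max A}\big(1+g(z(i),B)\big).
$$
The remainder $\xi_{\nu'}$ is small in a high moment.

**Lemma 4.7.** *If $z$ is uniform on $\Omega_j(\sigma)$ and $0\le\nu'\le\nu$, then*
$$
\big(\mathbb E\,\xi_{\nu'}(z)^{2Q}\big)^{1/(2Q)}\le n^{-\epsilon/12}.
$$

*Proof.* Fix $A$ with $|A|=Q$. Since $\psi_A^{2Q}\ge0$, its sum over $\Omega_j(\sigma)$ can only increase if we drop the adjacency requirements among the nodes $z(i)$, $i\in A$. Dropping them multiplies the nominal count by at most $p^{-Q^2}$.

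Expand $\psi_A^{2Q}$ as a sum over $B_1,\dots,B_{2Q}$. Fix these sets, let $D$ be their union, and put $d=2Qs-|D|$. Let $\iota=1$ if some $B_\ell$ is disjoint from all the others, and let $\iota=0$ otherwise.

Fix the nodes $z(i)$ with $i\in F\setminus A$. The sum over the remaining nodes is now a product of $Q$ factors
$$
\sum_v\ \prod_{\ell=1}^{2Q}g(v,B_\ell).
$$
In each factor, $v$ ranges over the nodes of one block that are adjacent to $\sigma$ and to the fixed nodes. Let $M$ be the nominal number of such $v$. We claim that each factor has absolute value at most
$$
M\,4^Qp^{-2Qs}\,n^{-\iota/4}.\tag{4.5}
$$
For $\iota=0$ this follows from $|g|\le p^{-s}$. For $\iota=1$, suppose that $B_1$ is disjoint from the other sets. Expand $\prod_{\ell\ge2}g(v,B_\ell)$ into $2^{2Q-1}$ indicators, with coefficients of absolute value at most $p^{-2Qs}$. By Lemma 4.1(a), the sum of $g(v,B_1)$ against any one of these indicators is at most $2n^{-1/4}M$ in absolute value, because the two nominal counts cancel. The lemma applies since at most $w+Q+2Q^2\le2w$ nodes are involved. This proves (4.5).

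Now sum over the nodes $z(i)$ with $i\in F\setminus A$. Each index $i>\max A$ carries the weight $p^{-2Qs}$ and the requirement that $z(i)$ be adjacent to all of $D$. It therefore multiplies the nominal count by $p^{-d}$, and there are at most $w$ such indices. Dividing by $|\Omega_j(\sigma)|$ and using $\nu'\le\nu$, we obtain
$$
\mathbb E\,\psi_A^{2Q}\le4p^{-Q^2}\big(4^Qp^{-2Qs}\big)^Q\ \mathbb E_{B_1,\dots,B_{2Q}\sim\nu}\big[p^{-wd}n^{-\iota Q/4}\big].\tag{4.6}
$$

If $\iota=0$, the intersection graph of the sets $B_\ell$ has at most $Q$ components, so $d\ge Q$. In either case,
$$
n^{-\iota Q/4}\le n^{\epsilon d/5}\,n^{-\epsilon Q/5}.
$$
Reveal the sets $B_\ell$ in turn. By (4.3), the next set has at least $t$ nodes in the union of the earlier ones with probability at most $(2Qs\,p^wn^{-\epsilon/4})^t$. The number $d$ is the sum of these overlaps, so
$$
\mathbb E\big[(p^{-w}n^{\epsilon/5})^d\big]\le\Big(\sum_{t\ge0}(2Qs\,n^{-\epsilon/20})^t\Big)^{2Q}\le4^Q.
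$$
Substituting in (4.6) and taking roots shows that the $L^{2Q}$ norm of $\psi_A$ is at most $2^{Q+2}p^{-2Q^2}n^{-\epsilon/10}$. There are at most $k^Q$ sets $A$, so the triangle inequality and (4.1) complete the proof. ∎

*Proof of Lemma 4.6.* Write $\mathbb E_Y$ and $\Pr_Y$ for expectation and probability when $z$ is uniform on $Y$. Consider any collection of at most $n^{2L}$ measures $\nu'\le\nu$. Lemma 4.7 and the bound $|Y|\ge n^{-L}|\Omega_j(\sigma)|$ give
$$
\mathbb E_Y\max_{\nu'}|\xi_{\nu'}|\le\big(n^L\cdot n^{2L}\big)^{1/(2Q)}n^{-\epsilon/12}\le n^{-\epsilon/24}.\tag{4.7}
$$

We first estimate $\mathbb E_Y\phi_\nu$. For $1\le|A|<Q$, expand $g_A$ into indicators and apply Lemma 4.1(b) to each of them. The main terms cancel, so
$$
\big|\mathbb E_Y\,\mathbb E_{B\sim\nu}\,g_A\big|\le2^{Q+1}p^{-Q^2}n^{-\epsilon/36}.
$$
The sum of these bounds over $A$ is $o(1)$, while $A=\emptyset$ contributes $1$. Together with (4.7), this gives
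$$
\mathbb E_Y\phi_\nu=1+o(1).\tag{4.8}
$$

Now suppose that the lemma fails. For each $B$ in the support of $\nu$, the $\kappa$-core of $Y_B$ is then empty. By Lemma 4.2, every element of $Y_B$ contains a member of a family $\mathcal H(B)$ with at most $h\kappa^a$ sets of each size $a\in[1,L]$.

For a set $T$, let $\nu_T$ be the restriction of $\nu$ to $\{B:T\in\mathcal H(B)\}$, and let $\beta_T$ be its total mass. For every $z\in Y$,
$$
\phi_\nu(z)\le\sum_{T\subseteq z,\ |T|\le L}\phi_{\nu_T}(z)\le k^Qp^{-Q^2}\sum_{T\subseteq z,\ |T|\le L}\beta_T+(k+1)^L\max_T|\xi_{\nu_T}(z)|.
$$
Since $Y$ is $n^{1/2}$-spread and $\kappa\le n^{0.05}$,
$$
\mathbb E_Y\sum_{T\subseteq z,\ |T|\le L}\beta_T=\mathbb E_{B\sim\nu}\sum_{T\in\mathcal H(B)}\Pr_Y[z\supseteq T]\le h\sum_{a\ge1}(\kappa n^{-1/2})^a\le n^{-0.4}.
$$
There are at most $n^{2L}$ sets $T$, so (4.7) bounds the last term. Hence $\mathbb E_Y\phi_\nu=o(1)$, contradicting (4.8). ∎

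## 5 Conclusions

We have shown that cutting planes and branching on variables cannot turn the theta body relaxation into a polynomial-size certificate for cliques of logarithmic size in random or planted graphs. The same argument gives superpolynomial lower bounds for general resolution and cutting planes on the standard clique formulas.

Three questions remain.

1. We expect the true exponent to be of order $k$. The square root arises because we need $p^{-Q^2}$ to be a small power of $n$, in particular in the applications of Lemma 4.1(b).
2. Our proof needs a bounded number of groups, and hence $k=O(\log N)$. It would be valuable to reach all $k$ below $\sqrt N$, where the relaxations of [2, 3] begin to succeed.
3. We do not treat branching on general linear disjunctions, or cuts in the matrix variables used in [2].

## A Appendices

### A.1 Proof of Lemma 4.1

For (a), the count is binomial with mean at least $np^{2w}\ge n^{0.9}$. By the Chernoff bound, the required estimate fails with probability at most $2\exp(-n^{0.4}/3)$. There are at most $k(kn+1)^{2w}=\exp(O(\log^2n))$ choices of $i$ and $D$, so a union bound applies.

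For (b), let $M=\lceil n^{\epsilon/12}\rceil$. Fix $a$, $b$, $H$, and tuples $\alpha^1,\dots,\alpha^M,\beta^1,\dots,\beta^M$ whose entries are all distinct. The $M^2$ events that $(\alpha^i,\beta^j)$ has the edges prescribed by $H$ are independent, and each has probability $p^{|H|}$. By Hoeffding's inequality, the fraction that occur is $p^{|H|}\pm n^{-\epsilon/36}$, except with probability at most $2\exp(-2Mn^{\epsilon/36})$. The number of choices is $\exp(O(Q^2+QM\log n))$. With high probability, the estimate therefore holds for all of them.

Given random tuples $\alpha$ and $\beta$ as in (b), draw $M$ independent copies of each. All their entries are distinct except with probability at most $(2QM)^2n^{-\epsilon/4}\le n^{-\epsilon/36}$. The expected fraction of pairs that have the prescribed edges is exactly the probability in (b), and the claim follows. ∎

### A.2 Proof of Lemma 4.3

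Let $(\sigma,\mu_1,\dots,\mu_P)$ be a witness. Let $y\in\operatorname{conv}x(S)$ be the mean of $x(\mathbf z)$ under $\mu_1\times\dots\times\mu_P$. We show that $y\in\mathrm{TH}(G)$.

We have $y_v=1$ for $v\in\sigma$. Let $J$ be the rest of the support of $y$. Each $v\in J$ is adjacent to all of $\sigma$ and satisfies $y_v\le1/\kappa$. Also, $\tau=\sum_{v\in J}y_v=k-|\sigma|$ lies in $[1,k]$.

Let $A$ be the adjacency matrix of $G$, and define
$$
X_{vv}=y_v,\qquad X_{uv}=y_uy_vA_{uv}/p\quad\text{for distinct }u,v\in J,\qquad X_{uv}=y_uy_v\quad\text{otherwise.}
$$
Then $X$ vanishes on distinct nonadjacent pairs. The matrix $X-yy^T$ is zero outside $J\times J$. On $J\times J$ it equals $D+D\chi D$, where $D=\operatorname{Diag}(y_v)_{v\in J}$ and $\chi_{uv}=A_{uv}/p-1$. It therefore suffices to show that $\|D^{1/2}\chi D^{1/2}\|\le1$.

Draw $u,u',v,v'$ independently from the distribution $y/\tau$ on $J$. Then
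$$
\|D^{1/2}\chi D^{1/2}\|^4\le\operatorname{Tr}\big((D\chi)^4\big)=\tau^4\,\mathbb E[\chi_{uv}\chi_{vu'}\chi_{u'v'}\chi_{v'u}].
$$
Expand the product into sixteen indicators, and apply Lemma 4.1(b) to the tuples $(u,u')$ and $(v,v')$. The main terms cancel, so the right-hand side is at most $32k^4p^{-4}n^{-\epsilon/36}$. By (4.1), this is less than $1$. ∎

## References

[1] R. Alweiss, S. Lovett, K. Wu, J. Zhang. Improved bounds for the sunflower lemma. *Ann. of Math.* 194 (2021).

[2] B. P. W. Ames. Guaranteed recovery of planted cliques and dense subgraphs by convex relaxation. *J. Optim. Theory Appl.* 167 (2015).

[3] B. P. W. Ames, S. A. Vavasis. Nuclear norm minimization for the planted clique and biclique problems. *Math. Program.* 129 (2011).

[4] A. Atserias, I. Bonacina, S. F. de Rezende, M. Lauria, J. Nordström, A. Razborov. Clique is hard on average for regular resolution. *J. ACM* 68 (2021).

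[5] B. Barak, S. Hopkins, J. Kelner, P. K. Kothari, A. Moitra, A. Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. *SIAM J. Comput.* 48 (2019).

[6] P. Beame, R. Impagliazzo, A. Sabharwal. The resolution complexity of independent sets and vertex covers in random graphs. *Comput. Complexity* 16 (2007).

[7] O. Beyersdorff, N. Galesi, M. Lauria. Parameterized complexity of DPLL search procedures. *ACM Trans. Comput. Log.* 14 (2013).

[8] O. Beyersdorff, N. Galesi, M. Lauria, A. Razborov. Parameterized bounded-depth Frege is not optimal. *ACM Trans. Comput. Theory* 4 (2012).

[9] V. Chvátal. Determining the stability number of a graph. *SIAM J. Comput.* 6 (1977).

[10] S. F. de Rezende, D. Engström, Y. Ghannane, D. A. Janett, A. Riazanov. Average-case hardness of binary-encoded clique in proof and communication complexity. arXiv:2605.10941 (2026).

[11] S. F. de Rezende, A. Potechin, K. Risse. Clique is hard on average for unary Sherali–Adams. *FOCS* (2023).

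[12] U. Feige, R. Krauthgamer. The probable value of the Lovász–Schrijver relaxations for maximum independent set. *SIAM J. Comput.* 32 (2003).

[13] A. Garg, M. Göös, P. Kamath, D. Sokolov. Monotone circuit lower bounds from resolution. *Theory Comput.* 16 (2020).

[14] M. Göös, T. Pitassi, T. Watson. Query-to-communication lifting for BPP. *SIAM J. Comput.* 49 (2020).

[15] M. Grötschel, L. Lovász, A. Schrijver. Relaxations of vertex packing. *J. Combin. Theory Ser. B* 40 (1986).

[16] A. Haken, S. A. Cook. An exponential lower bound for the size of monotone real circuits. *J. Comput. System Sci.* 58 (1999).

[17] M. Lauria, P. Pudlák, V. Rödl, N. Thapen. The complexity of proving that a graph is Ramsey. *Combinatorica* 37 (2017).

[18] S. Lovett, R. Meka, I. Mertz, T. Pitassi, J. Zhang. Lifting with sunflowers. *ITCS* (2022).

[19] S. Pang. Large clique is hard on average for resolution. *CSR* (2021).

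[20] D. Sokolov. Random $(\log n)$-CNF are hard for cutting planes (again). *STOC* (2024).
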